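\documentclass[12pt,a4paper,leqno]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{pro}[lemm]{Proposition}
\theoremstyle{remark}
\newtheorem{remk}[lemm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RM}{{\mathbb R}}
\newcommand{\CM}{{\mathbb C}}
\newcommand{\HM}{{\mathbb H}}
\newcommand{\CP}{\CM\mathbf{P}}
\newcommand{\HP}{\HM\mathbf{P}}
\newcommand{\Hy}{\mathbf{H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\Ric}{\mathrm{Ric}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title[Yamabe invariants and K\"ahler--Einstein metrics]{Yamabe invariants
of simply connected manifolds and positive K\"ahler--Einstein metrics}
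\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Fubini--Study metric is known to realize the Yamabe invariant of the
complex projective plane. We show that in complex dimension at least three
no K\"ahler--Einstein metric of positive scalar curvature realizes the
Yamabe invariant. The main step is a gap theorem: the invariant of a closed
simply connected manifold of dimension $n\geq 5$ is either zero or at least
$4^{-1/n}$ times that of the sphere.
\end{abstract}

\maketitle

\section*{Introduction.}

{\flushleft\it Motivations}. -- The Yamabe invariant of a closed manifold
is a minimax value of the normalized total scalar curvature, a functional
whose critical points are the Einstein metrics. A basic problem is to decide
which Einstein metrics realize this value; they are called {\sl supreme} in
\cite{lebrun-survey}. Round spheres are supreme, and C.~LeBrun proved that
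the Fubini--Study metric of $\CP^2$ is supreme too \cite{lebrun}. As far as
we know, the question has remained open for every $\CP^m$ with $m\geq 3$. We
answer it here, for these spaces and for all other K\"ahler--Einstein
manifolds of positive scalar curvature in these dimensions.

\medskip

{\flushleft\it Notations}. -- The real dimension is $n\geq 5$, and we set
\[ q=\frac{n}{n-2},\qquad p=2q,\qquad a=2(q+1)=\frac{4(n-1)}{n-2}. \]
The Yamabe constant $Y(g)$ of a Riemannian $n$-manifold, compact or not, is
the infimum of $E(u)/\|u\|_p^2$ over compactly supported functions $u\neq0$,
where
\[ E(u)=\int \left( a|du|^2+\Scal_g\,u^2\right) d\!\vol_g . \]
The Yamabe invariant of a closed manifold $M$ is $\sigma(M)=\sup_g Y(g)$. It
is at most $\sigma_n=\sigma(S^n)=n(n-1)\omega_n^{2/n}$, where $\omega_n$ is
the volume of the unit sphere. When these numbers are positive, we measure
them by
\[ \theta(g)=\left(Y(g)/\sigma_n\right)^{n/2},\qquad
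\theta(M)=\left(\sigma(M)/\sigma_n\right)^{n/2}. \]
By Obata's theorem, a closed Einstein manifold with $\Ric=(n-1)g$ has
$\theta(g)=\vol(g)/\omega_n$. The Laplacian is
$\Delta=\mathrm{div}\,\nabla$, and $\Hy^w_c$ is the simply connected space
form of dimension $w$ and curvature $-c^2$, so that $\Hy^w_0=\RM^w$.

\medskip

{\flushleft Our answer is the following.}

\smallskip

{\flushleft\bf Theorem}. {\sl Let $(M,g)$ be a compact K\"ahler--Einstein
manifold of positive scalar curvature and complex dimension $m\geq 3$. Then
$Y(g)<\sigma(M)$. In particular, the Fubini--Study metric realizes the
Yamabe invariant of $\CP^m$ only when $m\leq 2$.}

\medskip

What is needed is a good lower bound for $\sigma(M)$. The closest earlier
results are due to B.~Ammann, M.~Dahl and E.~Humbert. Extending
O.~Kobayashi's theorem on connected sums \cite{kobayashi}, they proved in
\cite{adh-surgery} that a surgery of codimension at least $3$ cannot push the
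invariant below a positive threshold. They deduced that the positive
invariants of simply connected $n$-manifolds are bounded away from zero, by a
constant which is not explicit. In \cite{adh-product,adh-square,adh-low},
partly relying on work of J.~Petean and J.~M.~Ruiz \cite{petean-ruiz}, they
obtained explicit bounds for $2$-connected manifolds and in dimensions $5$
and $6$. These bounds are too small for our purpose in low dimensions. For
$n\geq7$ they also leave out surgeries of codimension $3$, which are needed
in general when $\pi_2(M)\neq0$.

\smallskip

We follow the same topological scheme, with two new analytic ingredients. The
first is an estimate for the Yamabe constant of $\Hy^w_c\times V$, where $V$
is a positive Einstein manifold. It combines an interpolation inequality on
$V$ with mass transportation in the other factor, and it applies to $V=S^2$.
The second is a proof of the surgery theorem by localization, in which
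codimension $3$ plays no special role. Together they yield a statement that
does not involve any complex structure.

\smallskip

{\flushleft\bf Theorem} (technical version). {\sl Let $M$ be a closed simply
connected manifold of dimension $n\geq5$ which admits a metric of positive
scalar curvature. Then $\theta(M)\geq\frac12$, that is,
\[ \sigma(M)\ \geq\ 4^{-1/n}\,\sigma(S^n). \]
If $n=6$, then $\theta(M)>0.54$. Moreover,
\[ \theta(\CP^3)>0.70,\qquad \theta(\CP^4)>0.571,\qquad
\theta(\CP^5)>0.63 . \]}

{\flushleft\it Remarks}.
1.-- All other closed simply connected manifolds of dimension $n\geq5$ have
$\sigma(M)=0$, by a theorem of Petean \cite{petean}. Since
$\sigma_n<2\pi e\,n$, the invariant of a simply connected manifold is
therefore either zero or within $24$ of $\sigma_n$, whatever the dimension.
In dimensions $5$ and $6$ our lower bounds exceed $59.8$ and $78.4$; those of
\cite{adh-low} are $45.1$ and $49.9$.

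2.-- It follows that a supreme Einstein metric with $\Ric=(n-1)g$ on a simply
connected manifold has at least half the volume of the unit sphere. The exact
value of $\sigma(\CP^m)$ for $m\geq3$ is not determined by our arguments.

\smallskip

{\flushleft\it Contents of the note}. Section 1 deals with the model spaces
$\Hy^w_c\times V$ and ends with the numerical bounds we need, all of which
are evaluations of closed formulas. In section 2 these bounds are carried
over to fibre bundles and through surgeries, and both theorems are proved.

\medskip

\section{The model inequality and its consequences}

In this section $V$ is a closed connected Einstein manifold of dimension
$v\geq2$, with Ricci curvature $v-1$ and scalar curvature $s=v(v-1)$. We fix
$w\geq1$ with $n=v+w\geq5$; the constants $p$, $q$, $a$ always refer to $n$.
The Riemannian measure of $V$, normalized to have mass one, is denoted by
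$\nu$.

A number $\eta\in(0,1)$ will be called {\sl admissible} if one of the
following holds:

\smallskip

\begin{enumerate}
\item[{\bf(A)}] $\eta\leq\eta_0=\bigl(1+w/(n-2)^2\bigr)^{-1}$;
\item[{\bf(B)}] $1-\eta\geq\dfrac{3ws\,\eta^2}{16\lambda(n-2)^2}$, where
$\lambda>0$ is such that, for $r=\dfrac{2n}{n-3}$ and all functions
$\varphi$ on $V$,
\begin{equation}\label{eq:interp}
\|\varphi\|_{L^r(\nu)}^2\ \leq\ \|\varphi\|_{L^2(\nu)}^2
+\frac{r-2}{\lambda}\,\|d\varphi\|_{L^2(\nu)}^2 .
\end{equation}
\end{enumerate}

\smallskip

\noindent Both conditions persist when $\eta$ is decreased.

\begin{remk}\label{rem:B}
Condition (B) will serve in two cases only. By a theorem of J.~R.~Licois and
L.~V\'eron \cite{licois-veron} (see also \cite{del}), if $r>2$ and
$r(v-2)<2v$, then \eqref{eq:interp} holds with
\[ \lambda=(1-t)\lambda_1(V)+tv,\qquad t=\frac{(v-1)^2(r-1)}{v(v+2)+r-1}, \]
where $\lambda_1(V)$ is the first positive eigenvalue of $-\Delta$. For
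$V=S^2$ and $w=4$ this gives $\lambda=2$, and $\eta=0.95$ is admissible. For
$V=\CP^2$ and $w=4$ we have $\lambda_1=6$, $r=16/5$ and $\lambda=588/131$,
and $\eta=0.949$ is admissible.
\end{remk}

Our first lemma is a curved analogue of the inequality of M.~del Pino and
J.~Dolbeault \cite{dpd}. For $\eta=1$, the quotient involved would be the
weighted Yamabe functional of J.~Case \cite{case}. The variation used in the
proof is that of the fast diffusion equation, as in
\cite{demange,del,savare-toscani}.

\begin{lemm}\label{lem:fibre}
If $\eta$ is admissible, every $u\in H^1(V)$ satisfies
\[ \left(\int|u|^p d\nu\right)^{n+w-2}\leq
\left(\frac1{\eta s}\int\left(a|du|^2+\eta s\,u^2\right)d\nu\right)^{v}
\left(\int|u|^{q+1}d\nu\right)^{2w}. \]
\end{lemm}

\begin{proof}
Call the three integrals $P$, $F$ and $Z$, in this order. We prove the
inequality with $(v,w)$ replaced by real exponents $v'\in(v,n)$ and
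$w'=n-v'$; it then suffices to let $v'$ tend to $v$. By homogeneity, we must
show that constants minimize $F^{v'}Z^{2w'}$ under the constraint $P=1$.

The usual Gagliardo--Nirenberg inequality bounds $F^vZ^{2w}$ from below on
$\{P=1\}$. As $v'>v$ and $w'<w$, minimizing sequences are bounded in $H^1$.
The exponent $p$ is subcritical on $V$, so there is a minimizer $u\geq0$. It
solves
\[ -a\Delta u+\eta s\,u=\alpha u^{p-1}-\beta u^q \]
with $\alpha,\beta>0$, hence is positive and smooth. Write $u=Q^{-(n-2)/2}$
and $G=|dQ|^2/Q$. The equation becomes
\begin{equation}\label{eq:EL}
(n-1)(2\Delta Q-nG)+\eta s\,Q=\alpha Q^{-1}-\beta .
\end{equation}
Let $\la\cdot\ra$, $\Var$ and $\Cov$ denote mean, variance and covariance
for the probability measure $Z^{-1}Q^{1-n}\nu$, and put
\[ D=\la|dQ|^2\ra,\qquad y=-\Cov(\Delta Q,Q). \]
Integration by parts gives
\begin{equation}\label{eq:means}
\la\Delta Q\ra=(n-1)\la G\ra,\qquad \la Q\Delta Q\ra=(n-2)D,
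\end{equation}
so that $F=Z\bigl((n-2)\la\Delta Q\ra+\eta s\la Q\ra\bigr)$ and
$\la\Delta Q\ra\la Q\ra=y+(n-2)D$.

We now vary $Q$ in the direction $\dot Q=Q(\Delta Q-nG)$. Then $\dot P=0$,
$\dot Z=Z\la\Delta Q\ra$ and
\[ \frac{\dot F}{(n-2)Z}=-(n-1)\la2(\Delta Q)^2-3nG\Delta Q+n^2G^2\ra
+2\eta sD . \]
On the other hand, Bochner's formula integrated against $Q^{1-n}$ reads
\[ \la|\nabla dQ|^2\ra+(v-1)D=\Bigl\la(\Delta Q)^2-\tfrac32(n-1)G\Delta Q
+\tfrac12n(n-1)G^2\Bigr\ra . \]
Since $|\nabla dQ|^2\geq(\Delta Q)^2/v'$, we obtain
\begin{align*}
-\frac{\dot F}{2(n-2)Z}
&=\la n|\nabla dQ|^2-(\Delta Q)^2\ra+\bigl(n(v-1)-\eta s\bigr)D\\
&\geq\frac{w'}{v'}\la(\Delta Q)^2\ra+\bigl(n(v-1)-\eta s\bigr)D .
\end{align*}
At a minimizer, $v'\dot F+2w'F\la\Delta Q\ra=0$. Therefore
\begin{equation}\label{eq:key}
(n-2)\Var(\Delta Q)+kD\ \leq\ \eta s\,y,
\end{equation}
where
\[ k=\frac{n(n-2)}{w'}\bigl(v'(v-1)-\eta s\bigr)\ >\
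\frac{n(n-2)}{w}\,s(1-\eta). \]
Suppose that $Q$ is not constant. Then $D>0$ and $y>0$, and \eqref{eq:key}
together with the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:key2}
kD\ \leq\ \eta s\,y-(n-2)\frac{y^2}{\Var Q}\,.
\end{equation}
It remains to bound $\Var Q$ from above.

In case (A), take the covariance of \eqref{eq:EL} with $Q$. We have
$\Cov(Q^{-1},Q)\leq0$, and $(n-1)\Cov(G,Q)=D-y$ by \eqref{eq:means}. Thus
$\eta s\Var Q\leq(n-2)y+nD$, and \eqref{eq:key2} yields
\[ kD\ \leq\ \eta s\,y\,\frac{nD}{(n-2)y+nD}\ <\ \frac{n\,\eta s}{n-2}\,D . \]
This contradicts (A), which can be written $(n-2)^2(1-\eta)\geq w\eta$.

In case (B), we claim that $\Var Q\leq 3nD/(4\lambda)$. The claim is
homogeneous in $Q$, so that, writing $M_j=\int Q^{-j}d\nu$, we may assume
$M_{n-3}=1$ while proving it. Then $M_{n-2}\geq1$ and
$M_{n-1}^2\leq M_{n-2}M_n$, whence
\[ M_{n-1}\Var Q=1-\frac{M_{n-2}^2}{M_{n-1}}\leq1-M_n^{-1/2}
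\leq\tfrac12\log M_n . \]
Inequality \eqref{eq:interp} for $\varphi=Q^{-(n-3)/2}$ gives
$\log M_n\leq\frac{3n}{2\lambda}M_{n-1}D$, and the claim follows. Maximizing
the right-hand side of \eqref{eq:key2} over $y$, we now find
\[ kD\ \leq\ \frac{(\eta s)^2}{4(n-2)}\Var Q\ \leq\
\frac{3n(\eta s)^2}{16\lambda(n-2)}\,D, \]
which contradicts (B).
\end{proof}

We turn to the product. Its Yamabe constant will be estimated in terms of
\begin{multline}\label{eq:K}
K=K(v,w)=\frac{\omega_v\,(v-1)^{v/2}}{\omega_n\,(n-1)^{n/2}}
\left(\frac{\pi(n-2)(n+v-2)}{n-1}\right)^{w/2}\\
\times\frac{\Gamma\left(\frac{n+v}2\right)}{\Gamma(n)}
\left(\frac{2n-2}{n+v-2}\right)^{n}
\end{multline}
and of
\[ \mu=\frac{w-1}{(v-1)(n-1)}\ <\ \frac1{v-1}\,. \]

\begin{pro}\label{pro:model}
Let $\eta$ be admissible, $c\in[0,1]$ and $z=c^2$. The product metric of
$\Hy^w_c\times V$ satisfies $E(u)\geq s(1-\mu)\|u\|_2^2$ and
\begin{equation}\label{eq:one}
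\theta\ \geq\ \frac{\vol V}{\omega_v}\,K\,\min\{\eta,\,1-\mu z\}^{v/2}.
\end{equation}
If $V$ is the unit sphere, it also satisfies
\begin{align}
\theta\ &\geq\ z^{v/2},\label{eq:two}\\
\theta^2\ &\geq\ K\,\min\{\eta z(2-z),\ z(2-z-\mu z)\}^{v/2}.
\label{eq:three}
\end{align}
\end{pro}

\begin{proof}
Let $\rho=1+cx_1$ on $\RM^w$. Then $\Hy^w_c$ is the domain $\{\rho>0\}$ with
the metric $\rho^{-2}|dx|^2$. We work with the conformal metric
$|dx|^2+\rho^2g_V$ on the product, whose scalar curvature is
$s(1-z)\rho^{-2}$. For a smooth compactly supported $U$, set $b=v/(q+1)$ and
\begin{align*}
A&=a\iint|\nabla_xU+b\,U\nabla\log\rho|^2\rho^v\,d\nu\,dx,\\
B_t&=\iint\left(a|d_VU|^2+ts\,U^2\right)\rho^{v-2}\,d\nu\,dx .
\end{align*}
Integrating the cross term by parts and using $ab(v-1-b)=s(1-\mu)$, we get
\begin{equation}\label{eq:A}
A=\iint\left(a|\nabla_xU|^2\rho^v-zs(1-\mu)U^2\rho^{v-2}\right)d\nu\,dx .
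\end{equation}
It follows that $E(U)=(A+B_{1-\mu z})\vol V$. This proves the first
assertion, because the squared $L^2$ norm for the product metric corresponds
to $\vol V\iint U^2\rho^{v-2}$.

We next adapt the transportation argument of D.~Cordero-Erausquin,
B.~Nazaret and C.~Villani \cite{cnv}. Consider the functions of $x$
\[ f=\rho^v\!\int|U|^pd\nu,\qquad \zeta=\rho^v\!\int|U|^{q+1}d\nu,\qquad
h=\frac{\rho^{v-2}}{\eta s}\int\left(a|d_VU|^2+\eta sU^2\right)d\nu, \]
and normalize $U$ by $\int f\,dx=1$. Lemma \ref{lem:fibre} gives
\[ f^{1-1/n}\ \leq\ \zeta^{w/n}\,(fh)^{v/2n}, \]
the powers of $\rho$ being the same on both sides. Let $H$ be a compactly
supported probability density on $\RM^w$, and let $\nabla\psi$ be the Brenier
map sending $f$ to $H$. We may take $\psi$ convex and Lipschitz on $\RM^w$.
If $J$ is the determinant of its Alexandrov Hessian, then
$f=H(\nabla\psi)J$ almost everywhere on $\{f>0\}$, and
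$wJ^{1/w}\leq\Delta\psi$ in the sense of distributions (see \cite{cnv}). By
H\"older's inequality,
\[ \int H^{1-1/n}=\int f^{1-1/n}J^{1/n}\leq
\left(\int\zeta J^{1/w}\right)^{w/n}
\left(\frac{B_\eta}{\eta s}\right)^{v/2n}. \]
The choice of $b$ ensures that
$|\nabla\zeta|\leq(q+1)\rho^v\int|U|^q\,|\nabla_xU+bU\nabla\log\rho|\,d\nu$.
As $(q+1)^2/a=(n-1)/(n-2)$, this gives
\[ w\int\zeta J^{1/w}\leq-\int\nabla\zeta\cdot\nabla\psi\leq
\left(\frac{n-1}{n-2}\,A\int|\xi|^2H(\xi)\,d\xi\right)^{1/2}. \]
By truncation, the resulting inequality extends to
$H=C^{-1}(1+|\xi|^2)^{-n}$, where $C=\pi^{w/2}\Gamma(\frac{n+v}2)/\Gamma(n)$.
For this density,
\[ \int|\xi|^2H=\frac{w}{n+v-2},\qquad
\int H^{1-1/n}=C^{1/n}\,\frac{2n-2}{n+v-2}. \]
Substituting these values, we arrive at
\[ \left(\frac Aw\right)^{w}\left(\frac{B_\eta}v\right)^{v}\geq
\eta^v\,(n-1)^n\left(\frac{\omega_n}{\omega_v}K\right)^2 . \]
The inequality of arithmetic and geometric means then shows that, for all
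$U$ and all $\tau>0$,
\begin{equation}\label{eq:AB}
(A+\tau B_\eta)\vol V\ \geq\ (\tau\eta)^{v/n}
\left(\frac{\vol V}{\omega_v}K\right)^{2/n}\sigma_n\|U\|_p^2 .
\end{equation}
Taking $\tau=1$ and replacing $\eta$ by $\min\{\eta,1-\mu z\}$ proves
\eqref{eq:one}.

Finally, let $V$ be the unit sphere and $c>0$. The metric
$|dx|^2+(\rho/c)^2g_V$ is that of an open subset of $\RM^n$. By \eqref{eq:A},
the Euclidean Sobolev inequality takes the form
\[ (A+zB_{1-\mu})\vol V\ \geq\ z^{v/n}\sigma_n\|U\|_p^2 , \]
and \eqref{eq:two} follows. Moreover, with $t=(2-z-\mu z)/(2-z)>0$,
\[ 2\,(A+B_{1-\mu z})=(A+zB_{1-\mu})+\bigl(A+(2-z)B_t\bigr). \]
We bound the last term by \eqref{eq:AB}, with $\min\{\eta,t\}$ in place of
$\eta$. The geometric mean of the two bounds gives \eqref{eq:three}.
\end{proof}

\begin{lemm}\label{lem:K}
Let $\Theta_d=\omega_d\left(\frac{d-1}{2\pi e}\right)^{d/2}$. This sequence
is increasing, and
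\[ K(v,w)\geq\Theta_v\,e^{-\frac1{4(n-1)}},\qquad
\Theta_v\geq\sqrt{2/e}\;e^{-\frac1{6(v-1)}} . \]
In particular $K>2/3$ if $v=2$, and $K>0.74$ if $v\geq3$.
\end{lemm}

\begin{proof}
In Stirling's formula $\Gamma(x+1)=\sqrt{2\pi x}\,(x/e)^xe^{\epsilon(x)}$,
the function $\epsilon$ is decreasing and $0<\epsilon(x)<1/(12x)$. It gives
$\Theta_d=\sqrt{2/e}\,e^{-\epsilon((d-1)/2)}$ and, with $j=n-1$,
\[ K=\frac{\Theta_v}{\Theta_n}\;e^{\epsilon(j-w/2)-\epsilon(j)}
\left(\frac{(1-1/j)^w}{1-w/2j}\right)^{1/2}. \]
The last fraction decreases with $w$ in the range $w\leq j-1$. It is
therefore at least $2(1-1/j)^{j-1}/(1+1/j)\geq(2/e)\,e^{-1/2j}$. This proves
the two inequalities. The numerical bounds follow from $n\geq5$,
$\Theta_2=2/e$ and $\Theta_3=2\sqrt\pi\,e^{-3/2}>0.79$.
\end{proof}

We can now estimate the models that occur in surgeries. Let $\Lambda(v,w)$ be
the infimum over $c\in[0,1]$ of the constants $\theta$ of
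$\Hy^w_c\times S^v$.

\begin{lemm}\label{lem:Lambda}
We have $\Lambda(v,1)=1$, and $\Lambda(v,w)\geq\frac12$ in all cases.
Moreover $\Lambda(v,w)>0.54$ if $n=6$, and $\Lambda(3,5)>0.573$.
\end{lemm}

\begin{proof}
If $w=1$, the model does not depend on $c$ and \eqref{eq:two} applies with
$z=1$. Let now $w\geq2$, and take $\eta=\eta_0$ unless otherwise stated.

Assume first that $v=2$. Then $\eta=\frac{n-2}{n-1}\geq\frac34$ and
$\mu=\frac{n-3}{n-1}<\eta$. If $z\geq\frac12$ we use \eqref{eq:two}, and if
$\mu z\leq\frac14$ we use \eqref{eq:one}. In the remaining case,
$\frac14<\mu z<\eta z<z<\frac12$. Both entries of the minimum in
\eqref{eq:three} are then at least $\frac38$, and $\theta^2\geq\frac14$.

Assume next that $v\geq3$. We have
$\eta^{v/2}\geq\exp\bigl(-\frac{vw}{2(n-2)^2}\bigr)\geq e^{-1/3}$, so that
$K\eta^{v/2}>0.53$. Put $z_0=\frac{v-1}{v+2}$. If $z\leq z_0$, then
\[ (1-\mu z)^{v/2}\geq\left(1+\tfrac1{v+1}\right)^{-v/2}
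\geq\exp\left(-\tfrac12+\tfrac1{2(v+1)}\right). \]
Since $n-1\geq v+1$, Lemma \ref{lem:K} gives
\[ K(1-\mu z)^{v/2}\geq\frac{\sqrt2}{e}
\exp\left(\tfrac1{4(v+1)}-\tfrac1{6(v-1)}\right)
\geq\frac{\sqrt2}{e}\,e^{-1/48}>\frac12, \]
and \eqref{eq:one} concludes. If $z\geq z_0$, we use \eqref{eq:three}. For
the first entry,
\[ \bigl(z(2-z)\bigr)^{v/2}\geq\left(1-\tfrac9{(v+2)^2}\right)^{v/2}
\geq\tfrac12 , \]
directly if $v=3$ and by Bernoulli's inequality if $v\geq4$. The second entry
is at least $z(2-\frac v{v-1}z)$. This function is concave, and its values at
$z_0$ and $1$ are
\[ \left(1+\tfrac{v+8}{(v-1)(v+4)}\right)^{-1}\qquad\text{and}\qquad
\left(1+\tfrac1{v-2}\right)^{-1}. \]
Their powers of exponent $v/2$ are at least $2^{-3/2}$ if $v=3$, and at least
$e^{-1}$ if $v\geq4$. Hence
$\theta^2\geq\min\{0.53\times0.5,\ 0.74\times0.35\}>\frac14$.

Let now $n=6$. For $(v,w)=(2,4)$ we have $K=20/27$ and $\mu=3/5$, and we take
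$\eta=0.95$ from Remark \ref{rem:B}. Then \eqref{eq:one} gives
$\theta>0.5407$ for $z\leq0.45$, \eqref{eq:three} gives $\theta^2>0.42$ for
$0.45\leq z\leq0.55$, and \eqref{eq:two} covers $z\geq0.55$. For $(3,3)$ we
have $\eta=16/19$ and $\mu=1/5$; we get $\theta>0.57$ from \eqref{eq:one} if
$z\leq0.7$, and from \eqref{eq:two} otherwise. For $(4,2)$ we have
$\eta=8/9<1-\mu$, and \eqref{eq:one} gives $\theta>0.58$.

Finally, for $(v,w)=(3,5)$, formula \eqref{eq:K} gives $K>0.806$, while
$\eta=36/41$ and $\mu=2/7$. If $z\leq0.69$, then \eqref{eq:one} gives
$\theta>0.579$. If $z\geq0.69$, then \eqref{eq:two} gives $\theta>0.5731$.
\end{proof}

The last lemma of this section concerns the models for fibre bundles.

\begin{lemm}\label{lem:flat}
The products $\RM^w\times\CP^2$ and $\RM^w\times\HP^2$ satisfy
$\theta\geq\frac12$ for all $w\geq1$. The products $\RM^4\times S^2$,
$\RM^4\times\CP^2$ and $\RM^8\times S^2$ satisfy $\theta>0.70$,
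$\theta>0.571$ and $\theta>0.63$ respectively.
\end{lemm}

\begin{proof}
We use \eqref{eq:one} with $z=0$. The ratio $\vol V/\omega_v$ is $3/4$ for
$\CP^2$ and $256/343$ for $\HP^2$. For $\HP^2$ we have $\eta_0\geq24/25$, and
Lemma \ref{lem:K} gives
\[ \theta\geq\tfrac{256}{343}\sqrt{2/e}\;e^{-1/42-1/32}
\left(\tfrac{24}{25}\right)^4>0.51 . \]
For $\CP^2$ we need $K\eta_0^2\geq\frac23$, where
$\eta_0=\frac{(w+2)^2}{(w+1)(w+4)}$. If $w\geq7$, then $\Theta_4=6/e^2$ and
Lemma \ref{lem:K} give $K\eta_0^2\geq6e^{-2-1/40}(81/88)^2>0.67$. If
$w\leq6$, formula \eqref{eq:K} gives the lower bounds
\[ \begin{array}{c|cccccc}
w&1&2&3&4&5&6\\ \hline
K(4,w)&0.91&0.87&0.85&0.84&0.83&0.83\\
K\eta_0^2&0.73&0.68&0.67&0.68&0.68&0.69
\end{array} \]
For $\RM^4\times S^2$ and $\RM^4\times\CP^2$ we take $\eta$ from Remark
\ref{rem:B}. As $K(2,4)=20/27$ and $K(4,4)=2646/3125$, the bounds are
\[ \tfrac{20}{27}\times0.95>0.70,\qquad
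\tfrac34\times\tfrac{2646}{3125}\times0.949^2>0.571 . \]
For $\RM^8\times S^2$, Lemma \ref{lem:K} gives
$\theta\geq\frac2e\,e^{-1/36}\times\frac89>0.63$.
\end{proof}

\medskip

\section{The bundles and their surgeries}

To pass from the models to closed manifolds, we keep track of the $L^2$ bound
in Proposition \ref{pro:model} together with the Yamabe constant. Given
$Y,\gamma>0$, we say that a Riemannian manifold has {\sl property}
$(Y,\gamma)$ if
\[ E(u)\geq Y\|u\|_p^2\qquad\text{and}\qquad E(u)\geq\gamma\|u\|_2^2 \]
for all compactly supported $u$. This property is inherited by open subsets.
Two metrics will be called {\sl $\varepsilon$-close} if
$e^{-\varepsilon}g\leq g'\leq e^\varepsilon g$ and
$|\Scal_g-\Scal_{g'}|\leq\varepsilon$. Manifolds need not be connected here:
a disjoint union of manifolds with positive Yamabe constants, or invariants,
has the smallest of them as its own.

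\begin{lemm}\label{lem:local}
{\rm(i)} If $g$ has property $(Y,\gamma)$ and bounded scalar curvature, then
for small $\varepsilon$ every metric $\varepsilon$-close to $g$ has property
$((1-C\varepsilon)Y,(1-C\varepsilon)\gamma)$. The constant $C$ depends only
on $n$, $\gamma$ and $\sup|\Scal_g|$.

{\rm(ii)} Let $\chi_i$ be finitely many Lipschitz functions on a closed
manifold, with $\sum\chi_i^2=1$ and $a\sum|d\chi_i|^2\leq\varepsilon<\gamma$.
If each $\chi_i$ is supported in an open set with property $(Y,\gamma)$, then
$Y(g)\geq(1-\varepsilon/\gamma)Y$.
\end{lemm}

\begin{proof}
In (i), the form $E$ controls the squared $H^1$ norm, so that changing the
metric changes $E(u)$ by $O(\varepsilon)E(u)$. In (ii), the IMS localization
formula gives
\[ E(u)=\sum E(\chi_iu)-a\int\sum|d\chi_i|^2u^2\geq
\left(1-\frac\varepsilon\gamma\right)\sum E(\chi_iu), \]
and $\sum\|\chi_iu\|_p^2=\sum\|\chi_i^2u^2\|_{p/2}\geq\|u\|_p^2$.
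\end{proof}

The next lemma is the bundle version of a result of K.~Akutagawa, L.~Florit
and J.~Petean on products \cite{afp}; compare \cite{adh-square}.

\begin{lemm}\label{lem:bundle}
Let $N$ be the total space of a bundle over a closed $w$-manifold, with fibre
$V$ as in section 1 and structure group acting by isometries. Then
$\sigma(N)\geq Y(\RM^w\times V)$.
\end{lemm}

\begin{proof}
Fix a connection, a metric $h$ on the base and $\varepsilon>0$. Cover the
base by finitely many trivializing charts in which $h$ is Euclidean up to a
factor $e^{\pm\varepsilon}$, and choose subordinate functions with
$\sum\chi_i^2=1$. Give $N$ the connection metric over $R^2h$. As
$R\to\infty$, its scalar curvature is $s+O(R^{-2})$, while the connection
forms and the $d\chi_i$ have norm $O(R^{-1})$. For large $R$, the preimage of
each chart is thus $2\varepsilon$-close to an open subset of
$\RM^w\times V$. Lemma \ref{lem:local} applies, and we let $\varepsilon$ tend
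to zero.
\end{proof}

The neck used below is that of \cite{adh-surgery}. Localization replaces the
analysis of limits of solutions of the Yamabe equation, which is where
codimension $3$ causes difficulties in \cite{adh-square}.

\begin{lemm}\label{lem:surgery}
Let $N$ be a closed $n$-manifold with $\sigma(N)>0$, and let $N'$ be obtained
from it by a surgery on a sphere of dimension $w-1$ and codimension
$v+1\geq3$. Then $\theta(N')\geq\min\{\theta(N),\Lambda(v,w)\}$.
\end{lemm}

\begin{proof}
Let $g_1$ be a metric on $N_1=N$ with $Y(g_1)>0$, and let $(N_2,g_2)$ be the
unit sphere. Both contain a framed copy of $S=S^{w-1}$, and $N'$ is obtained
by gluing the complements of tubular neighbourhoods of these copies.

Let $h_i$ be the metric induced by $g_i$ on $S$, and $r$ the distance to $S$.
On $N_i\setminus S$, put $\hat g_i=\Phi^2g_i$, where $\Phi$ is positive and
equal to $1/r$ near $S$. In normal coordinates, with $t=-\log r$, the metric
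$\hat g_i$ differs from
\begin{equation}\label{eq:end}
dt^2+e^{2t}h_i+g_{S^v}
\end{equation}
by a tensor which is $O(e^{-t})$ in the $C^2$ norm of \eqref{eq:end}. In
particular its scalar curvature is bounded. Since $Y(g_i)>0$, the form $E$ of
$g_i$ controls the squared $H^1$ norm. It therefore controls
$\int\Phi^2u^2$, by Hardy's inequality in codimension at least $3$. By
conformal invariance, $\hat g_i$ has property $(Y(g_i),\gamma)$ for some
$\gamma>0$.

Let $T$ be large. Cut off the error term on $T-1\leq t\leq T$, so that both
metrics equal \eqref{eq:end} for $t\geq T$. Keep the parts $\{t\leq2T\}$ and
join them by a cylinder of length $T$. The coordinate $t$ of the first part
extends across this cylinder, and the coordinate of the second part is
$5T-t$. On $[T,4T]\times S\times S^v$ we use the metric
\[ dt^2+e^{2f(t)}h(t)+g_{S^v}. \]
Here $(f,h)$ equals $(t,h_1)$ for $t\leq2T$ and $(5T-t,h_2)$ for $t\geq3T$,
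and $h(t)$ is always a convex combination of $h_1$ and $h_2$. Rescaling fixed
profiles, we arrange that
\[ f\geq T,\qquad|f'|\leq1,\qquad|f''|+|h'|+|h''|=O(1/T). \]
This defines a metric $g_T$ on $N'$. Its scalar curvature over $[T,4T]$ is
\[ v(v-1)-w(w-1)f'(t)^2+O(1/T). \]

Fix $\varepsilon>0$ and $L>0$. Cover $S$ by finitely many charts $W_l$ in
which every convex combination of $h_1$ and $h_2$ agrees, up to a factor
$e^{\pm\varepsilon}$, with a metric with constant coefficients. Choose
subordinate functions with $\sum\psi_l^2=1$. Choose also functions
$\chi_j(t)$, supported in open intervals $I_j$ of length $L$, with
$\sum\chi_j^2=1$ and $\sum(\chi_j')^2=O(L^{-2})$. Merge those for which
$I_j\subset\{t<2T\}$ into a single function, by taking the square root of the
sum of their squares, and extend it by $1$ over the rest of the first part.
Do the same for $I_j\subset\{t>3T\}$. Replace each remaining $\chi_j$ by the
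products $\chi_j\psi_l$. The squares of the resulting functions add up to $1$
on $N'$, and their squared gradients add up to $O(L^{-2})+o(1)$ as
$T\to\infty$.

On $\{t<2T\}$ and $\{t>3T\}$, the metric $g_T$ is $O(e^{-T})$-close to
$\hat g_1$ and $\hat g_2$ respectively. On each remaining box
$I_j\times W_l\times S^v$, for $T$ large, it is $2\varepsilon$-close to
\[ dt^2+e^{2ct}|dx|^2+g_{S^v}, \]
where $c\in[-1,1]$ is a value of $f'$ on $I_j$ and $x$ is a linear change of
the coordinates of $W_l$. This is the metric of $\Hy^w_{|c|}\times S^v$ in
horospherical coordinates. The $L^2$ bound of Proposition \ref{pro:model} is
positive and independent of $c$. Lemma \ref{lem:local} now gives
\[ \theta(g_T)\geq(1-\delta)\min\{\theta(g_1),\Lambda(v,w)\}, \]
where $\delta$ is arbitrarily small if we take $\varepsilon$ small, $L$
large, and then $T$ large. It remains to let $Y(g_1)$ tend to $\sigma(N)$.
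\end{proof}

\begin{lemm}\label{lem:gap}
If $M$ is closed and simply connected, with $n\geq5$ and $\sigma(M)>0$, then
$\theta(M)\geq\frac12$. If $n=6$, then $\theta(M)>0.54$.
\end{lemm}

\begin{proof}
Assume that $M$ is spin. Its $\alpha$-invariant vanishes, by the theorem of
Lichnerowicz and Hitchin. According to S.~Stolz \cite{stolz} (see also
\cite{kreck-stolz}), $M$ is then spin bordant to the total space $N$ of an
$\HP^2$-bundle with structure group $\mathrm{PSp}(3)$.

Assume that $M$ is not spin. S.~F\"uhring has shown that the oriented bordism
ring is generated by total spaces of $\CP^2$-bundles whose structure group
acts by isometries \cite{fuehring}. The product of such a space with any
closed manifold is again of this type. Hence $M$ is oriented bordant to a
disjoint union $N$ of such spaces.

In both cases we take $N=S^n$ if the bordism class is zero. Lemmas
\ref{lem:flat} and \ref{lem:bundle} give $\theta(N)\geq\frac12$ when the base
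has positive dimension. Otherwise $N$ consists of copies of $\HP^2$, whose
Einstein metric has $\theta=256/343$. By the bordism argument of M.~Gromov
and H.~B.~Lawson \cite{gromov-lawson}, $M$ is obtained from $N$ by finitely
many surgeries of codimension at least $3$. Lemmas \ref{lem:Lambda} and
\ref{lem:surgery} then give the first claim. They also give the second, since
both bordism groups vanish in dimension $6$.
\end{proof}

The following lemma completes the proof of the technical version of the
Theorem.

\begin{lemm}\label{lem:CP}
We have $\theta(\CP^3)>0.70$, $\theta(\CP^4)>0.571$ and $\theta(\CP^5)>0.63$.
\end{lemm}

\begin{proof}
The twistor fibrations $\CP^3\to\HP^1$ and $\CP^5\to\HP^2$ have fibre $S^2$
and structure group $\mathrm{SO}(3)$, so that Lemmas \ref{lem:flat} and
\ref{lem:bundle} apply directly.

For $\CP^4$, let $\gamma$ be the tautological bundle of $\HP^1=S^4$, seen as
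a complex vector bundle of rank two, and let
$N=\mathbf{P}(\CM\oplus\gamma)$. This is a $\CP^2$-bundle over $S^4$, so that
$\theta(N)>0.571$. The complement of the zero section in $\gamma$ is
$\CM^4\setminus\{0\}$. Therefore the complement of the section
$\mathbf{P}(\CM)$ in $N$ is the complement of a point in
$\mathbf{P}(\CM\oplus\CM^4)$. In other words, $N$ is obtained from $\CP^4$ by
replacing a ball by the disc bundle of $\gamma$, and $N=\CP^4\#\HP^2$ for a
suitable orientation of $\HP^2$.

The double $\HP^2\#\overline{\HP}{}^2$ of this disc bundle bounds a
$D^5$-bundle over $S^4$, which is a ball with one handle of index $4$. A
surgery on the belt sphere $S^4$ turns it into $S^8$. Thus $\CP^4$ is
obtained from $N\sqcup\overline{\HP}{}^2$ by a connected sum, followed by a
surgery with $(v,w)=(3,5)$. Lemmas \ref{lem:Lambda} and \ref{lem:surgery}
give $\theta(\CP^4)>0.571$.
\end{proof}

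\begin{lemm}
If $(M,g)$ is a compact K\"ahler--Einstein manifold of positive scalar
curvature and complex dimension $m\geq3$, then $\theta(g)<\theta(M)$.
\end{lemm}

\begin{proof}
The manifold $M$ is Fano, hence simply connected. Its volume is determined by
$c_1(M)^m$ and the Einstein constant, and Obata's theorem gives
\[ \theta(g)=\theta_m\,\frac{c_1(M)^m}{(m+1)^m},\qquad
\theta_m=\left(\frac{m+1}{2m-1}\right)^m
\frac{1\cdot3\cdots(2m-1)}{2\cdot m!}, \]
where $\theta_m$ is the value for the Fubini--Study metric. This sequence
decreases, because
\[ \frac{\theta_{m+1}}{\theta_m}=\left(1+\frac1{m+1}\right)^{m+1}
\left(\frac{2m-1}{2m+1}\right)^m<e\cdot e^{-1}. \]
Its first terms are
\[ \theta_3=0.64,\quad\theta_4=\tfrac{21875}{38416}<0.570,\quad
\theta_5=\tfrac{14}{27}<0.52,\quad\theta_6<0.48 . \]

K.~Fujita proved that $c_1(M)^m\leq(m+1)^m$ for every K\"ahler--Einstein Fano
manifold \cite{fujita}. If $m\geq6$, we thus have $\theta(g)<\frac12$, and
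Lemma \ref{lem:gap} concludes. If $M=\CP^m$ with $m=3$, $4$ or $5$, we use
Lemma \ref{lem:CP}.

In the remaining cases we use the theorem of C.~Li and M.~Miao
\cite{li-miao}: a K-semistable Fano manifold other than $\CP^m$, in
particular a K\"ahler--Einstein one, satisfies $c_1(M)^m\leq2m^m$. This gives
$\theta(g)\leq0.54$ for $m=3$, $\theta(g)<0.47$ for $m=4$ and
$\theta(g)<0.42$ for $m=5$. Lemma \ref{lem:gap} applies again, and the
Theorem is proved.
\end{proof}

\bigskip

\begin{thebibliography}{99}

\bibitem{afp} K.~Akutagawa, L.~Florit and J.~Petean, \emph{On Yamabe
constants of Riemannian products}, Comm. Anal. Geom. \textbf{15} (2007).

\bibitem{adh-surgery} B.~Ammann, M.~Dahl and E.~Humbert, \emph{Smooth Yamabe
invariant and surgery}, J. Differential Geom. \textbf{94} (2013).

\bibitem{adh-product} B.~Ammann, M.~Dahl and E.~Humbert, \emph{The conformal
Yamabe constant of product manifolds}, Proc. Amer. Math. Soc. \textbf{141}
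(2013).

\bibitem{adh-square} B.~Ammann, M.~Dahl and E.~Humbert,
\emph{Square-integrability of solutions of the Yamabe equation}, Comm. Anal.
Geom. \textbf{21} (2013).

\bibitem{adh-low} B.~Ammann, M.~Dahl and E.~Humbert, \emph{Low-dimensional
surgery and the Yamabe invariant}, J. Math. Soc. Japan \textbf{67} (2015).

\bibitem{case} J.~S.~Case, \emph{A Yamabe-type problem on smooth metric
measure spaces}, J. Differential Geom. \textbf{101} (2015).

\bibitem{cnv} D.~Cordero-Erausquin, B.~Nazaret and C.~Villani, \emph{A
mass-transportation approach to sharp Sobolev and Gagliardo--Nirenberg
inequalities}, Adv. Math. \textbf{182} (2004).

\bibitem{dpd} M.~del Pino and J.~Dolbeault, \emph{Best constants for
Gagliardo--Nirenberg inequalities and applications to nonlinear diffusions},
J. Math. Pures Appl. \textbf{81} (2002).

\bibitem{demange} J.~Demange, \emph{Improved Gagliardo--Nirenberg--Sobolev
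inequalities on manifolds with positive curvature}, J. Funct. Anal.
\textbf{254} (2008).

\bibitem{del} J.~Dolbeault, M.~J.~Esteban and M.~Loss, \emph{Nonlinear flows
and rigidity results on compact manifolds}, J. Funct. Anal. \textbf{267}
(2014).

\bibitem{fuehring} S.~F\"uhring, \emph{Bordism and projective space bundles},
arXiv preprint (2020).

\bibitem{fujita} K.~Fujita, \emph{Optimal bounds for the volumes of
K\"ahler--Einstein Fano manifolds}, Amer. J. Math. \textbf{140} (2018).

\bibitem{gromov-lawson} M.~Gromov and H.~B.~Lawson, \emph{The classification
of simply connected manifolds of positive scalar curvature}, Ann. of Math.
\textbf{111} (1980).

\bibitem{kobayashi} O.~Kobayashi, \emph{Scalar curvature of a metric with
unit volume}, Math. Ann. \textbf{279} (1987).

\bibitem{kreck-stolz} M.~Kreck and S.~Stolz, \emph{$\HP^2$-bundles and
elliptic homology}, Acta Math. \textbf{171} (1993).

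\bibitem{lebrun} C.~LeBrun, \emph{Yamabe constants and the perturbed
Seiberg--Witten equations}, Comm. Anal. Geom. \textbf{5} (1997).

\bibitem{lebrun-survey} C.~LeBrun, \emph{Einstein metrics and the Yamabe
problem}, in Trends in Mathematical Physics, AMS/IP Stud. Adv. Math.
\textbf{13} (1999).

\bibitem{li-miao} C.~Li and M.~Miao, \emph{On the volume of K-semistable Fano
manifolds}, arXiv preprint (2025).

\bibitem{licois-veron} J.~R.~Licois and L.~V\'eron, \emph{A class of
nonlinear conservative elliptic equations in cylinders}, Ann. Scuola Norm.
Sup. Pisa Cl. Sci. \textbf{26} (1998).

\bibitem{petean} J.~Petean, \emph{The Yamabe invariant of simply connected
manifolds}, J. Reine Angew. Math. \textbf{523} (2000).

\bibitem{petean-ruiz} J.~Petean and J.~M.~Ruiz, \emph{On the Yamabe constants
of $S^2\times\RM^3$ and $S^3\times\RM^2$}, Differential Geom. Appl.
\textbf{31} (2013).

\bibitem{savare-toscani} G.~Savar\'e and G.~Toscani, \emph{The concavity of
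R\'enyi entropy power}, IEEE Trans. Inform. Theory \textbf{60} (2014).

\bibitem{stolz} S.~Stolz, \emph{Simply connected manifolds of positive scalar
curvature}, Ann. of Math. \textbf{136} (1992).

\end{thebibliography}

\end{document}
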